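\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\begin{document}
\title{Analytic continuation of holomorphic maps along hypersurfaces of finite type.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

For $n>1$, a germ of a holomorphic map that sends one real-analytic hypersurface of $\C^n$ into another is often forced to continue along the whole source. Poincar\'e \cite{po} found this for pieces of the sphere in $\C^2$. For a connected strictly pseudoconvex source $M$, Pinchuk proved continuation along every path when the target $M'$ is the sphere \cite{pi1}, and when $M'\subset\C^n$ is compact, strictly pseudoconvex and nonspherical \cite{pi2}. Vitushkin, Ezhov and Kruzhilin \cite{vek} extended the latter result to hypersurfaces in arbitrary complex manifolds. Burns and Shnider \cite{bs} showed that it fails for compact spherical targets. The proofs in the nonspherical case follow the Chern--Moser chains of $M$, and so they stop where the Levi form degenerates.

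Degenerate sources have been handled when the target is real-algebraic, because its Segre varieties are then globally defined. Shafikov \cite{sh1}, \cite{sh2} did this for hypersurfaces. Hill and Shafikov \cite{hs} proved that a nondegenerate germ from a minimal CR manifold to a compact, essentially finite, real-algebraic manifold of the same CR dimension continues as a holomorphic correspondence. Strictly pseudoconvex targets of higher dimension were studied in \cite{sv} and \cite{iv}, and Mir and Zaitsev \cite{mz} obtained meromorphic continuation for maps from minimal generic manifolds to spheres of any dimension.

Hill and Shafikov asked whether the target may be merely real-analytic, and singled out the case of a pseudoconvex $M$ and a strictly pseudoconvex $M'$ in $\C^n$. The problem is posed again in the survey \cite[\S5]{pss}, where it is noted that even an isolated weakly pseudoconvex point of $M$ could not be treated.

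In this paper we settle that case. For a compact nonspherical strictly pseudoconvex target in $\C^n$, every germ continues along every path, as a holomorphic map, provided that $M$ has finite type. On the other hand, continuation can fail for a pseudoconvex $M$ that is minimal and essentially finite, which are the hypotheses of \cite{hs}. For real-algebraic targets we show that continuation as a correspondence needs no assumption on dimensions, rank or smoothness of the target.

The results are stated in Section 2. Section 3 contains preliminaries. Section 4 is devoted to the local continuation of the inverse map, and Section 5 completes the proof of the main theorem. Algebraic targets are treated in Section 6, and the counterexamples are in Section 7.

\section{Statement of Results.}

\subsection{Real-analytic targets}
A real-analytic hypersurface has \emph{finite type} if it contains no germ of a complex curve. A connected strictly pseudoconvex real-analytic hypersurface is \emph{nonspherical} if it is nowhere locally equivalent to the sphere. Our main result is the following.

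\begin{theorem}\label{t1}
Let $M$ be a connected real-analytic hypersurface of finite type in a complex manifold $X$ of dimension $n\ge2$. Let $M'$ be a nonspherical real-analytic hypersurface which bounds a relatively compact strictly pseudoconvex domain $D'$ in a Stein manifold of dimension $n$. Then each $q\in M$ has a neighborhood $U_q\subset X$ such that every germ of a holomorphic map at a point of $M\cap U_q$ that sends $M$ into $M'$ extends holomorphically to $U_q$.

In particular, a germ sending $M$ into $M'$, given at any point of $M$, continues holomorphically along every path in $M$.
\end{theorem}

The theorem applies to every compact connected nonspherical strictly pseudoconvex real-analytic $M'\subset\C^n$. No convexity is assumed of $M$. For $n=2$ finite type is the same as minimality. Compact real-analytic hypersurfaces of $\C^n$ have finite type \cite{df}, so the monodromy theorem, Hartogs' theorem and the maximum principle give the following.

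\begin{corollary}
Let $D\Subset\C^n$ have connected, simply connected, smooth real-analytic boundary, and let $D'$ be as above. Every nonconstant holomorphic germ that sends $\partial D$ into $\partial D'$ extends to a proper map $D\to D'$, holomorphic near $\overline D$.
\end{corollary}

By a \emph{holomorphic correspondence} on an open set $U$ of an $n$-dimensional manifold we mean an analytic subset of $U\times\PP^N$ of pure dimension $n$. The next result shows that the theorems of \cite{hs} do not hold for real-analytic targets.

\begin{theorem}\label{t2}
For every $n\ge3$ there exist a compact connected nonspherical strictly pseudoconvex real-analytic hypersurface $M'\subset\C^n$, a pseudoconvex real-algebraic hypersurface $M\subset\C^n$ which is minimal and essentially finite at every point, a complex disc $\Delta\subset M$ through $0$, and a locally biholomorphic map $f:M\setminus\Delta\to M'$ which does not extend to any neighborhood of $0$, even as a holomorphic correspondence.
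\end{theorem}

The other hypotheses of Theorem \ref{t1} are needed as well. We show in Section 7 that its conclusion fails if $M'$ is allowed to be spherical, or weakly pseudoconvex of finite type, or of larger dimension, or to lie in a manifold that is not Stein. The last failure does not occur for strictly pseudoconvex sources, by \cite{vek}.

We outline the proof of Theorem \ref{t1}. The Segre varieties of $M'$ are only locally defined, so instead of continuing the germ $f$ we continue its inverse, modulo the Segre map of $M$. The vector field $f_*(\partial/\partial w)$, where $w$ is a coordinate transversal to $M$, satisfies a Harnack inequality. If $f$ expands strongly, a normalized limit of these fields is an infinitesimal automorphism of the target; this idea goes back to Bedford and Pinchuk \cite{bp}. At small scales we classify the limits, and deduce that the inverse extends to a set of fixed size. At unit scale we show that no such limit can exist on the boundary of a Stein domain. Here we use Kerner's theorem on coverings, as Nemirovski and Shafikov did in \cite{ns}.

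\subsection{Real-algebraic targets}
Let $M'\subset\PP^N$ be any real-algebraic set. Write it as
\begin{equation}\label{herm}
M'=\{z': H_j(\iota(z'),\iota(z'))=0,\ j=1,\dots,l\},
\end{equation}
where $\iota$ is a Veronese map and the $H_j$ are Hermitian forms. Its Segre varieties are $Q'_{w'}=\{z':H_j(\iota(z'),\iota(w'))=0,\ j=1,\dots,l\}$. Those of $M$ are denoted by $Q_Z$.

\begin{theorem}\label{t3}
Let $M\subset X$ be a connected, simply connected, real-analytic generic submanifold, minimal at every point. Then $M$ has a neighborhood $U$ with the following property. Let $M'\subset\PP^N$ be real-algebraic, and let $f$ be a holomorphic map near $p\in M$ with $f(M)\subset M'$. Suppose that for all $Z$ in a nonempty open subset of $M$ near $p$,
\begin{itemize}
\item[$(*)$] no irreducible algebraic curve $C\subset M'$ through $f(Z)$ satisfies $f(Q_Z)\subset Q'_{w'}$ for all $w'\in C$.
\end{itemize}
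Then $f$ extends to a holomorphic correspondence on $U$. Its fibers over a dense open subset of $M$ are finite subsets of $M'$.
\end{theorem}

If $M$ is not simply connected, passing to the universal cover gives continuation along every path. Condition $(*)$ holds for every $f$ if $M'$ contains no algebraic curve, for instance if $M'$ is a compact subset of $\C^N$. It also holds in the setting of \cite{hs}, where $f(Q_Z)$ is open in $Q'_{f(Z)}$ and $M'$ is essentially finite. In that setting \cite{hs} also discusses finiteness of all fibers and splitting, about which we make no claim. The proof of Theorem \ref{t3} builds on the method of \cite{mz}. Related parametrizations were used for jet determination in \cite{lmr}, and conditions like $(*)$ appear in the algebraicity theorems of \cite{cms} and \cite{z}.

\section{Segre varieties and scaled coordinates.}

In Sections 3--5, $M$ and $M'$ are as in Theorem \ref{t1} and $q\in M$ is fixed. Constants in $\lesssim$ and $\asymp$ depend only on $M$, $q$ and $M'$, unless other data have been fixed. The word \emph{definable} refers to the structure $\mathbb R_{\rm an}$ of globally subanalytic sets. The members of a definable family have a bounded number of connected components \cite{dm}.

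\subsection{The source}
Choose coordinates $Z=(z,w)\in\C^{n-1}\times\C$ centered at $q$ with $T_0M=\{\im w=0\}$ and $Q_0=\{w=0\}$. Then
\[
Q_Z=\{Z_1:r(Z,\bar Z_1)=0\},\qquad r(Z,\bar Z_1)=\Theta(\bar z_1,Z)-\bar w_1,
\]
where $\Theta$ is holomorphic, $\Theta(\cdot,0)=0$ and $\Theta_w(0,0)=1$. Recall that $Z_1\in Q_Z$ if and only if $Z\in Q_{Z_1}$, and that $Z\in Q_Z$ if and only if $Z\in M$. Put
\[
\sigma_\chi(Z)=\big(\partial^\alpha_\chi\Theta(\chi,Z)\big)_{|\alpha|\le k},\qquad \sigma=\sigma_0 .
\]
A decreasing sequence of analytic sets is locally stationary. So we can fix $k$ such that, near the origin, $\sigma_\chi(Z_1)=\sigma_\chi(Z_2)$ if and only if $Q_{Z_1}=Q_{Z_2}$. The analytic set $\{Z:Q_Z=Q_0\}$ lies in $M$, and is therefore discrete. Hence there are an arbitrarily small ball $B$ centered at $0$ and $\eta>0$ such that $\sigma\neq0$ on $\overline B\setminus\{0\}$, and $|\sigma_\chi|>\eta$ on $\partial B$ for $|\chi|<\eta$. For these $\chi$, the map $\sigma_\chi$ is proper and finite over the ball of radius $\eta$. Its image $Y_\chi$ in that ball is an analytic set of dimension $n$. We write $Y=Y_0$.

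If $J$ is a holomorphic map from a manifold into $Y_\chi$, then $\sigma(Z)$ and $r(Z,\bar Z_1)$ do not depend on the choice of $Z\in\sigma_\chi^{-1}(J)$. They are continuous with analytic graphs, hence holomorphic. The same is true if $\chi$ varies holomorphically.

The following lemma is a quantitative form of finite type. Finite configurations of the kind used in its proof appear in \cite{ars}.

\begin{lemma}\label{type}
There is $\theta>0$ with the following property. If $E\subset B$, $\sigma(E)$ is connected, and $|r(Z_1,\bar Z_2)|\le c$ for all $Z_1,Z_2\in E$, then $\diam\sigma(E)\lesssim c^\theta$.
\end{lemma}

\begin{proof}
Let $B_1$ be a slightly larger ball. For $S\subset B_1$ put $S^\perp=B_1\cap\bigcap_{Z\in S}Q_Z$. The sets $S^\perp$ with $\#S\le j$ form a definable family, and so do their regular loci. Hence they have a bounded number of irreducible components.

Given any $S$, start with $S_0=\varnothing$. For each irreducible component of $S_i^\perp$ not contained in $S^\perp$, choose a point of $S$ whose Segre variety does not contain it, and add these points to $S_i$ to get $S_{i+1}$. The largest dimension of such a component drops at each step. So $S^\perp=S_{n+1}^\perp$, with $\#S_{n+1}$ bounded independently of $S$.

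It follows that $S^\perp\cap S^{\perp\perp}$ is an intersection of a bounded number of Segre varieties. It lies in $M$, so it is discrete, and its cardinality is at most a constant $N_1$. If $S\subset S^\perp$, then $S\subset S^\perp\cap S^{\perp\perp}$, and thus $\#S\le N_1$.

Therefore, on $\overline B^{N_1+1}$, the function $\prod_{i<j}|Z_i-Z_j|^2$ vanishes wherever $\sum_{i,j}|r(Z_i,\bar Z_j)|^2$ does. By the \L ojasiewicz inequality the first is bounded by a constant times a positive power of the second. A connected set of diameter $\delta$ contains $N_1+1$ points at mutual distances at least $\delta/2N_1$. Since $\sigma$ is Lipschitz, the lemma follows.
\end{proof}

\subsection{The target}
Fix a real-analytic defining function $\rho$ of $M'$. We write $\rho(x,\bar y)$ for its complexification, $\partial\rho(x,\bar y)$ for the differential in the first argument, and $Q'_y=\{x:\rho(x,\bar y)=0\}$.

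For each $a\in M'$ choose coordinates $x=(x',x_n)$ centered at $a$ in which a constant multiple of $\rho$ equals $\im x_n-|x'|^2$ up to terms of weight at least $3$, where $x'$ has weight $1$ and $x_n$ has weight $2$. These coordinates can be obtained from finitely many charts by a compact family of quadratic substitutions. For $0<s\le s_0$, replace $(x',x_n)$ by $(x'/s,x_n/s^2)$ and divide $\rho$ by $s^2$. We call the result the \emph{$(a,s)$-coordinates}. In them, uniformly on bounded sets,
\[
\rho(x,\bar y)=\rho_0(x,\bar y)+O(s),\qquad \rho_0(x,\bar y)=\frac{x_n-\bar y_n}{2i}-x'\cdot\bar y'.
\]
Let $H=\{\rho_0(x,\bar x)=0\}$ be the Heisenberg hypersurface. Put $P^t=\{|x'|<t,\ |x_n|<t^2\}$, and let $P(a,s)$ be the set given by $P^1$ in the $(a,s)$-coordinates. The constant $s_0$ is taken small.

Suppose that $s_\nu\to0$, and that $b_\nu\in M'$ tends to $b\in H$ in the $(a_\nu,s_\nu)$-coordinates. Taylor expansion shows that, along a subsequence, the change from the $(b_\nu,ts_\nu)$-coordinates to the $(a_\nu,s_\nu)$-coordinates converges to an affine automorphism of $H$. It takes $0$ to $b$ and has dilation factor comparable to $t$.

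Each $Q'_y$ is a graph over the $x'$-space. The part of it lying over a complex line will be called a \emph{Segre line}. There are $\kappa_1>0$ and a small ball $O\subset P^{1/4}$, centered at a point with $|x'|=1/8$ and $x_n=0$, such that
\begin{equation}\label{chain}
\text{any $x\in P^{\kappa_1}$ and $x_*\in O$ lie on a Segre line in some $Q'_y$, $y\in P^{1/4}$.}
\end{equation}
For $\rho_0$ one solves $x_n-x_{*n}=2i(x'-x_*')\cdot\bar y'$, and the solution persists for small $s$. The triples $(x,y,x_*)$ that avoid a given proper analytic set are dense among all such triples.

Finally, we recall Cartwright's theorem \cite[Theorem 2.3]{ha} in the following form. If $\varphi$ is holomorphic in the unit disc and takes no value more than $N_0$ times, then for $0<t_0<t_1<1$
\begin{equation}\label{cart}
\sup_{|t|\le t_1}|\varphi|\le C(N_0,t_0,t_1)\sup_{|t|\le t_0}|\varphi|.
\end{equation}

\section{Local continuation of the inverse map.}

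\begin{definition}
A holomorphic map $G$ from a connected neighborhood of $a\in M'$ into $Y$ is \emph{admissible} if it has generic rank $n$ and, for $x,y$ near $a$,
\begin{equation}\label{adm}
\rho(x,\bar y)=0,\quad \sigma(Z_1)=G(x),\quad\sigma(Z_2)=G(y)\quad\Longrightarrow\quad r(Z_1,\bar Z_2)=0.
\end{equation}
\end{definition}

If $f$ is a local equivalence of $M$ and $M'$ at a point near $0$, then $\sigma\circ f^{-1}$ is admissible. Extensions of $G$ are always required to take values in $Y$. Condition \eqref{adm} is analytic in $(x,\bar y)$, so it is preserved by continuation along $M'$.

Let $G$ be admissible on $P(a,s)$, and use the $(a,s)$-coordinates. Then \eqref{adm} holds on the connected manifold where $x\in P^{1/2}$, $y\in Q'_x$ and $|y'|<1/2$. On the complement $P^*$ of a proper analytic subset of $P^1$, the multiple-valued map $g=\sigma^{-1}\circ G$ splits locally into finitely many biholomorphic branches. Let $A\subset P^1\times B$ be the closure of their graphs. To each branch we attach the vector field
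\[
T=(dg)^{-1}\,\partial/\partial w,
\]
and we let $\hat T$ be the mean of these fields over all branches. For $Z_1\in B$ the function $F_{Z_1}(x)=r(g(x),\bar Z_1)$ is independent of the branch and holomorphic on $P^1$. Let $\varepsilon$ be the supremum of $|r_w(Z_1,\bar Z_2)-1|$ over the values $Z_1,Z_2$ of $g$ on $P^{1/2}$. We take $B$ so small that $\varepsilon$ is always small. Note that
\begin{equation}\label{TF}
\hat TF_{Z_1}=1+O(\varepsilon)\quad\text{on }P^{1/2}\cap P^*,\ \text{if }Z_1\in g(P^{1/2}).
\end{equation}

\begin{lemma}\label{harnack}
There are constants $\kappa,\kappa',\theta>0$ with the following property. If $G$ is admissible on $P(a,s)$, then $\hat T$ extends holomorphically to $P^\kappa$. Put $\lambda(a,G)=|\partial\rho(\hat T)(a)|$, computed with the unscaled $\rho$, and $c=s^2/\lambda(a,G)$. Then in the $(a,s)$-coordinates, for $x,y\in P^\kappa$:
\begin{enumerate}
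\item[(a)] $|\hat T(x)|\asymp|\partial\rho(x,\bar y)\hat T(x)|\asymp1/c$, and $|T-\hat T|\lesssim\varepsilon/c$ for each branch;
\item[(b)] $|r(Z_1,\bar Z_2)|\asymp c\,|\rho(x,\bar y)|$ whenever $(x,Z_1),(y,Z_2)\in A$;
\item[(c)] if $(a,p)\in A$, then $p\in M$, and near $(a,p)$ the set $A$ is given by $x=f(Z)$, where $f$ is holomorphic on the ball $B(p,\kappa'c)$ and sends $M$ into $M'$;
\item[(d)] $\diam G(P^\kappa)\lesssim c^\theta$ and $c\lesssim s^\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $h_T(x,\bar y)=\partial\rho(x,\bar y)T(x)$. Let $x\in P^{1/2}\cap P^*$, $y\in Q'_x$, $|y'|<1/2$ and $(y,Z_2)\in A$. The function $F_{Z_2}$ vanishes on $Q'_y$ near $x$, and $TF_{Z_2}=r_w\ne0$. Hence $h_T(x,\bar y)\neq0$. But
\[
h_T(x,\bar y)=T_n/2i-\bar y'\cdot T'+O(s)|T|.
\]
By Rouch\'e's theorem, $|T'|\le\frac32|T_n|$. Therefore $|h_T(x,\bar y)|\asymp|T(x)|$ for all $x\in P^{1/4}\cap P^*$ and $y\in P^{1/4}$.

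Now let $x,y\in P^{1/2}\cap P^*$ with $\rho(x,\bar y)=0$, and choose any branches at $x$ and at $y$. Then $r(g(x),\overline{g(y)})$ is locally a holomorphic multiple of $\rho(x,\bar y)$. Differentiating along $T(x)$ and along $\overline{T(y)}$, and using $\partial r/\partial\bar w_1=-1$, we get
\begin{equation}\label{refl}
h_T(x,\bar y)=-r_w\big(g(x),\overline{g(y)}\big)\,\overline{h_T(y,\bar x)}.
\end{equation}
So $|T(x)|\asymp|T(y)|$ if in addition $x,y\in P^{1/4}$. By \eqref{chain}, all branches of $T$ at all points of $P^{\kappa_1}\cap P^*$ have comparable length. Call it $1/c$ for the moment. In particular $\hat T$ is bounded, and extends holomorphically to $P^{\kappa_1}$.

For $x\in P^{\kappa_1/4}$, the covectors $\partial\rho(x,\bar y)$ with $y\in Q'_x\cap P^{\kappa_1}$ contain a uniformly independent basis. Apply \eqref{refl} to two branches at $x$ and one fixed branch at $y$. It shows that the two fields at $x$ differ by $O(\varepsilon/c)$. This proves (a) on $P^{\kappa_1/4}$. It also shows that $c\asymp s^2/\lambda(a,G)$, so we may take $c$ as in the statement.

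(b) The holomorphic field $c\hat T$ is bounded and uniformly transversal to $Q'_y$. So if $\kappa$ is small, each $x\in P^\kappa$ is reached from a point of $Q'_y$ by the complex flow of $c\hat T$ in a time $t$ with $|t|\asymp|\rho(x,\bar y)|$. Since $F_{Z_2}=0$ on $Q'_y$, \eqref{TF} gives $F_{Z_2}(x)=ct(1+O(\varepsilon))$.

(c) Given $x_1,x_2\in P^{\kappa/4}$, there is $y\in Q'_{x_1}\cap P^\kappa$ with $|\rho(x_2,\bar y)|\gtrsim|x_1-x_2|$. As $r$ is Lipschitz, (b) gives
\begin{equation}\label{inj}
|Z_1-Z_2|\gtrsim c\,|x_1-x_2|\qquad\text{for }(x_1,Z_1),(x_2,Z_2)\in A .
\end{equation}
So the projection of $A\cap(P^{\kappa/4}\times B)$ to $B$ is injective. It is open, because $A$ has pure dimension $n$. By \eqref{inj} its image is relatively closed in $B(p,\kappa'c)$ for small $\kappa'$, and so contains this ball. The inverse defines $f$. The remaining assertions follow from (b) with $x=y$.

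(d) The first inequality follows from (b) and Lemma \ref{type}. For the second, fix nonvanishing real-analytic one-forms $\alpha,\alpha'$ that annihilate the complex tangent spaces of $M$ and $M'$. Where the map $f$ of (c) is locally biholomorphic, $f^*\alpha'=\mu\alpha$, and by (a)
\[
|\mu|\asymp|\partial\rho(f_*\partial/\partial w)|\asymp s^2/c .
\]
Let $\mathcal R$ and $\mathcal R'$ be the squared norms, with respect to $\alpha$ and $\alpha'$, of the Chern--Moser curvature tensors (the Cartan tensors if $n=2$) \cite{cm}. Then $|\mathcal R|=|\mu|^e\,|\mathcal R'\circ f|$, where $e=2$ if $n>2$ and $e=4$ if $n=2$. The product $\psi$ of $\mathcal R$ and a suitable power of the Levi determinant is real-analytic on $M$ near $\overline B$. It depends only on $M$, and it is not identically zero because $M'$ is nonspherical. So its order of vanishing on $M\cap\overline B$ is at most some $l$. Since $\mathcal R'$ is bounded,
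\[
c^{\,l}\lesssim\sup_{M\cap B(p,\kappa'c)}|\psi|\lesssim(s^2/c)^e .
\]
This gives $c\lesssim s^\theta$ after decreasing $\theta$.
\end{proof}

We next continue $G$ along Segre varieties. Let $y\in P^{1/4}\cap P^*$, fix a branch $g$ at $y$, and suppose that $g(y)=(z_1,w_1)$ with $|z_1|<\eta$. Call a point $x\in Q'_y$, not necessarily in $P^1$, \emph{regular} if $h_T(y,\bar x)\ne0$. This means that $Q'_x$ is transversal to $T(y)$. Then $g(Q'_x)$ is a graph $\bar w=\varphi(\bar z)$ near $g(y)$. Let $J(x)$ be the $k$-jet of $\varphi$ at $\bar z_1$. It is a rational function of the $k$-jets of $\bar g$ and of $\rho(x,\cdot)$ at $\bar y$, and it is holomorphic at regular points. By \eqref{adm}, the points of $Q'_y\cap P^{1/2}$ are regular and there
\[
J(x)=\sigma_{\bar z_1}(g(x)).
\]
If $|J|<\eta$ on a connected open set of regular points that meets $P^{1/2}$, then $J$ takes values in $Y_{\bar z_1}$ on that set, by the identity theorem. So $J$ determines holomorphic continuations of $G$ and of all the functions $F_{Z_1}$ to that set.

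\begin{lemma}\label{valence}
There is $N_0$, depending only on $M,q,M'$, with the following property. On a connected open subset of a Segre line in $Q'_y$ where it is defined as above, each component of $J$ and each function $F_{Z_1}$ is either constant or takes no value more than $N_0$ times.
\end{lemma}

\begin{proof}
The graph of $J$ on the line belongs to a definable family. The parameters are the coordinate system, the point $y$, the line, and the $k$-jet of $g$ at $y$. The graph of $F_{Z_1}$ is the set of pairs $(x,r(Z,\bar Z_1))$ with $Z\in B$ and $\sigma_{\bar z_1}(Z)=J(x)$. So it too belongs to a definable family, with $Z_1$ as a further parameter. The number of isolated points of the level sets is therefore bounded.
\end{proof}

We say that admissible maps $G_\nu$ on $P(a_\nu,s_\nu)$ \emph{collapse} if $G_\nu(a_\nu)\to0$ and $c_\nu\to0$. By Lemma \ref{harnack}(d), the second condition is automatic if $s_\nu\to0$. For a collapsing sequence we use the $(a_\nu,s_\nu)$-coordinates and pass to subsequences freely, so that the scaled defining functions converge. By (d) and Vitali's theorem, $G_\nu\to0$ locally uniformly on $P^1$. Hence all branches $g_\nu$ tend to $0$, and $\varepsilon_\nu\to0$.

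By (a), all branches of $c_\nu T_\nu$ converge on $P^\kappa$ to one holomorphic vector field $V$, and
\begin{equation}\label{h}
h(x,\bar y):=\partial\rho(x,\bar y)V(x)\ne0\qquad\text{for }x,y\in P^\kappa .
\end{equation}
Here $\rho$ is the limit defining function. By \eqref{refl}, $\re V$ is tangent to the limit hypersurface. Let $y_0\in P^\kappa$ and $(y_0,Z_\nu)\in A_\nu$. By (b) and \eqref{TF},
\begin{equation}\label{F}
F_\nu:=c_\nu^{-1}\,r(g_\nu,\bar Z_\nu)\to F\ \text{ on }P^\kappa,\qquad VF=1,\qquad F=0\text{ on }Q'_{y_0}.
\end{equation}

\begin{lemma}\label{limit}
Let $G_\nu$ collapse, with $s_\nu\to0$.
\begin{enumerate}
\item[(i)] On the set $\rho_0(x,\bar y)=0$ the function $h$ is a constant multiple of $\ell(x)\overline{\ell(y)}$, where either $\ell=1$, or $\ell=\rho_0(\cdot,\bar e)$ for some $e\in H$.
\item[(ii)] There is a constant $K$ such that, if $\ell$ has no zeros in $P^K$, then $G_\nu$ extends to $P^2$ for large $\nu$ and tends to $0$ there.
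\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_\nu\in P^*_\nu$ tend to $y\in P^\kappa$. Let $L_\nu\subset Q'_{y_\nu}$ be Segre lines that converge to an affine line $L$ meeting $P^\kappa$. The functions $c_\nu h_{T_\nu}(y_\nu,\bar x)$ converge to $h(y,\bar x)$, which is affine in $\bar x$ and nonzero on $P^\kappa$. So $L^*=\{x\in L:h(y,\bar x)\ne0\}$ is $L$ with at most one point removed. On compact subsets of $L^*$, $J_\nu$ is holomorphic for large $\nu$, and on $L\cap P^\kappa$ it tends to $0$. By Lemma \ref{valence} and \eqref{cart}, $J_\nu\to0$ locally uniformly on $L^*$. Hence $G_\nu$ and $F_\nu$ continue along $L_\nu$, and $G_\nu\to0$ on $L^*$. By Lemma \ref{valence} and \eqref{cart} again, $F_\nu$ is locally bounded there. Thus $F$ extends to a single-valued holomorphic function on $L^*$.

(i) Put $\mathbf x=(1,x)$ and write $\rho_0(x,\bar y)=\langle\mathbf x,\mathbf y\rangle$, a Hermitian form of signature $(n,1)$ up to sign. Being an infinitesimal automorphism of $H$, the field $V$ is induced by a nonzero matrix $\mathcal N\in\mathfrak{su}(n,1)$. Then $h=\langle\mathcal N\mathbf x,\mathbf y\rangle$ where $\rho_0=0$.

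Fix $y_0$ near $0$, and consider the covector $\omega(\xi)=\langle e^{-\xi\mathcal N}\,\cdot\,,\mathbf y_0\rangle$, $\xi\in\C$. By \eqref{F}, the flow of $V$ in time $-F(x)$ takes $x$ into $Q'_{y_0}$. That is, $\omega(F(x))\mathbf x=0$.

Let $L=\{\mathbf u+t\mathbf v\}$ be a line which crosses $Q'_{y_0}$ transversally near $0$ and makes a small angle with $\{x_n=0\}$. It lies in some $Q'_y$ with $y\in P^\kappa$, so the preceding paragraph applies to it. On $L^*$ we obtain $t=m(F(t))$, where $m(\xi)=-\omega(\xi)\mathbf u/\omega(\xi)\mathbf v$ is meromorphic. So $F$ is injective on $L^*$. It is therefore a M\"obius function, and so is $m$.

For fixed $\mathbf v$ this holds for an open set of vectors $\mathbf u\in\C^{n+1}$. The components of $\omega$ are exponential polynomials whose ratios are now seen to be rational. So $\omega(\xi)=e^{-\beta\xi}\,\omega_1(\xi)$, where $\beta$ is an eigenvalue of $\mathcal N$ and $\omega_1$ is a polynomial covector without zeros. For generic $\mathbf u$ the degree of $m$ is at least that of $\omega_1$. Hence $\deg\omega_1\le1$, which means $\omega(0)(\mathcal N-\beta)^2=0$. As $y_0$ ranges over an open set, $(\mathcal N-\beta)^2=0$ for some $\beta$. Taking the trace gives $\beta=0$.

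Since $\mathcal N$ is skew-Hermitian and $\mathcal N^2=0$, its image is isotropic, and so is a null line $\C\mathbf e$. Thus $\mathcal N$ is a multiple of $\langle\,\cdot\,,\mathbf e\rangle\mathbf e$. This is (i), with $\ell=1$ when $\mathbf e$ is the point at infinity.

(ii) Let $R$ be a large constant and $K=R+1$. Consider the connected manifold
\[
\mathcal W_\nu=\{(x,\bar y):y\in P^{\kappa/2},\ x\in Q'_y,\ |x'|<R\},
\]
with coordinates $(x',\bar y)$. For $y\in P_\nu^*$, continue $G_\nu$ along the Segre lines of $Q'_y$ through the point with $x'=0$. By (i) and the first paragraph of the proof, for large $\nu$ this gives a map $\mathcal G_\nu(x,\bar y)$ that tends to $0$ uniformly. It is holomorphic by the formula for $J_\nu$, and it extends to all of $\mathcal W_\nu$ by Riemann's theorem. For small $x'$ it equals $G_\nu(x)$. Hence it is everywhere locally constant on the fibers of the submersion $(x,\bar y)\mapsto x$.

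Over the Hartogs figure
\[
\Pi=\{|x'|<R,\ |x_n|<\kappa^2/8\}\cup\{R-1<|x'|<R,\ |x_n|<5\}
\]
this submersion has a continuous section, given by
\[
\bar y'=\frac{x_n\bar x'}{2i(1+|x'|^2)},\qquad\bar y_n=\frac{x_n}{1+|x'|^2}+O(s_\nu).
\]
Indeed, $y\in P^{\kappa/2}$ if $R$ is large. Composing $\mathcal G_\nu$ with the section gives a holomorphic map on $\Pi$ that equals $G_\nu$ near $0$ and tends to $0$ uniformly. By Hartogs' theorem it extends, with the same bound, to $\{|x'|<R,\ |x_n|<5\}\supset P^2$.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{radius}
There are $\eta_1,s_1>0$ such that every admissible germ $G$ at a point $a\in M'$ with $|G(a)|<\eta_1$ extends to $P(a,s_1)$.
\end{proposition}

\begin{proof}
Let $s(a,G)$ be the largest $s\le s_0$ such that $G$ extends to $P(a,s)$, and put $c(a,G)=s(a,G)^2/\lambda(a,G)$. We claim that there is $\delta>0$ with the following property. If $|G(a)|<\delta$ and $s=s(a,G)<\delta$, then $G$ continues along a path in $M'$ to a germ $G_1$ at a point $a_1$ such that
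\begin{equation}\label{desc}
s(a_1,G_1)\le s/2,\qquad c(a_1,G_1)\ge c(a,G),\qquad|G_1(a_1)-G(a)|\le s^{\theta^2/2}.
\end{equation}
The claim implies the proposition. Indeed, if $|G(a)|<\delta/2$ and $s(a,G)$ is small enough, the displacements in \eqref{desc} sum to less than $\delta/2$, so the step can be repeated indefinitely. Then $s\to0$ while $c$ does not decrease, which contradicts Lemma \ref{harnack}(d).

If the claim is false, there are germs $G_\nu$ at $a_\nu$, with $G_\nu(a_\nu)\to0$ and $s_\nu=s(a_\nu,G_\nu)\to0$, for which \eqref{desc} cannot be achieved. They collapse. By Lemma \ref{limit}(ii) and the maximality of $s_\nu$, we have $\ell\neq1$. So $\ell=\rho_0(\cdot,\bar e)$ with $e\in H\setminus\{0\}$. For $b\in H$ put $d(b)=|\ell(b)|^{1/2}$. This is comparable to the Heisenberg distance from $b$ to $e$.

Take a path in $H\setminus\{e\}$ starting at $0$, and paths in $M'$ converging to it in the $(a_\nu,s_\nu)$-coordinates. Let $b_\nu\to b$ be corresponding points. Suppose that $G_\nu$ has been continued to $P(b_\nu,ts_\nu)$ for some fixed $t>0$, with $G_\nu(b_\nu)\to0$ and with limit field proportional to $V$. In the $(b_\nu,ts_\nu)$-coordinates, $\ell$ has no zeros in $P^K$ provided that $t\le d(b)/K_1$, where $K_1$ is a constant. By Lemma \ref{limit}(ii) we can double $t$ until this bound is passed. The limit field stays proportional to $V$, by the identity theorem. We thus get an extension of a size that is uniform along the path, and we can move on to a nearby point.

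After finitely many such steps $G_\nu$ is continued to the end point, which we again call $b_\nu\to b$. For large $\nu$,
\[
d(b)/K_1\le s(b_\nu,G_\nu)/s_\nu\le K_2\,d(b).
\]
The upper bound holds for a large constant $K_2$, since otherwise \eqref{h}, applied on $P(b_\nu,K_2d(b)s_\nu)$, would give $h(e,\bar e)\ne0$. Moreover,
\[
\frac{\lambda(b_\nu,G_\nu)}{\lambda(a_\nu,G_\nu)}\to\frac{|h(b,\bar b)|}{|h(0,0)|}=\frac{d(b)^4}{d(0)^4}.
\]
So $c(b_\nu,G_\nu)/c(a_\nu,G_\nu)\gtrsim d(0)^4/d(b)^2$ for large $\nu$. If $b$ is chosen close enough to $e$, the first two conditions in \eqref{desc} hold. The number of steps does not depend on $\nu$, and by Lemma \ref{harnack}(d) each step changes $G_\nu$ by $O(s_\nu^{\theta^2})$. So the third condition holds as well for large $\nu$. This contradiction proves the claim.
\end{proof}

\section{Extension as a holomorphic map along $M$.}

So far we have not used that $M'$ lies in a Stein manifold. We embed that manifold into a Euclidean space, and measure lengths there.

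Let $W=\{|\rho|<\epsilon\}$ be a thin collar of $M'$, let $\Omega=D'\cup W$, and let $\pi:\tilde\Omega\to\Omega$ be the universal covering. Put $\tilde D=\pi^{-1}(\overline{D'})$. Its boundary is connected, because $\pi_1(M')\to\pi_1(D')$ is onto for a Stein domain of dimension at least $2$. The envelope of holomorphy of $W$ is $\Omega$. Kerner's theorem \cite{ke} (see also \cite[\S2.3]{ns}) states that the envelope of the universal covering of a domain in a Stein manifold is the universal covering of its envelope. Thus a germ of a holomorphic function that continues along all paths in $W$ defines a holomorphic function on $\tilde\Omega$, and acquires no new values there. The same extension applies to vector fields, through their components.

The next lemma is essentially Vitushkin's theorem on the germ of a mapping \cite{vi}.

\begin{lemma}\label{aut}
If $W$ is thin enough, every germ of a local automorphism of $M'$ extends to a holomorphic map on $\tilde\Omega$. Its differential on $\tilde D$ is bounded by a constant that depends only on $M'$.
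\end{lemma}

\begin{proof}
Apply Proposition \ref{radius} with $M=M'$, at finitely many points $q$ whose neighborhoods cover $M'$. Here $\sigma$ is an embedding, since the Levi form is nondegenerate. So every local automorphism extends to a neighborhood of fixed size, with values in a fixed compact set. By \eqref{inj} it is again a local automorphism at the nearby points of $M'$. Hence it continues along all paths in $W$, with a uniform bound. Now use Kerner's theorem and Cauchy's estimates.
\end{proof}

\begin{proposition}\label{bound}
There are $\eta_2,C>0$ such that $\lambda(a,G)\le C$ for every admissible germ with $|G(a)|<\eta_2$.
\end{proposition}

\begin{proof}
Call a sequence of admissible germs \emph{bad} if $a_\nu\to a\in M'$, $G_\nu(a_\nu)\to0$ and $\lambda(a_\nu,G_\nu)\to\infty$. Suppose that a bad sequence exists.

\emph{Step 1: a vector field without zeros.} By Proposition \ref{radius}, a bad sequence collapses on $P(a_\nu,s_1)$. By Lemma \ref{harnack} it is again bad at the points of $M'\cap P(a_\nu,\kappa s_1/2)$, with comparable constants $c_\nu$. Repeating this, we see that along any given path in $M'$ the maps $G_\nu$ continue for large $\nu$ and remain bad. So the limit field $V$ continues along all paths in a collar $W$ that is independent of the sequence. Its real part is tangent to $M'$, and $\partial\rho(V)\ne0$ on $M'$ by \eqref{h}.

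The functions $F_\nu$ of \eqref{F} continue together with $G_\nu$. Suppose that they are uniformly bounded on an open subset of $P^{\kappa}$, in one of the successive polydiscs. By \eqref{chain}, Lemma \ref{valence} and \eqref{cart}, they are uniformly bounded on $O$. For the same reason they are then uniformly bounded on all of $P^\kappa$. So boundedness passes from each polydisc to the next, and $F$ also continues along all paths in $W$. By Kerner's theorem, $V$ and $F$ extend to $\tilde\Omega$, and $VF=1$ there. Hence $V$ has no zeros in $\tilde\Omega$.

\emph{Step 2: a gradient estimate.} The holomorphic vector fields on $\tilde\Omega$ whose real part is tangent to $\partial\tilde D$ form a finite-dimensional real vector space \cite{cm}. Let $\mathcal C$ be the set of real multiples of all fields obtained in Step 1, from all bad sequences and all lifts of the point $a$. It is invariant under deck transformations.

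The cone $\mathcal C$ is closed. Indeed, since $\partial\tilde D$ is connected, each of its elements comes from a bad sequence based at one fixed point of $\partial\tilde D$, and a diagonal argument applies. The nonzero elements of $\mathcal C$ have no zeros. So $|dV|/|V|$ is bounded when $V$ ranges over the unit sphere of $\mathcal C$ and the point ranges over a compact fundamental set. By invariance,
\begin{equation}\label{grad}
|dV|\lesssim|V|\quad\text{on }\tilde D,\qquad V\in\mathcal C.
\end{equation}

\emph{Step 3: the real flow.} Fix $V\in\mathcal C\setminus\{0\}$, and let $\phi_t$, $t\in\mathbb R$, be its flow. It preserves $\tilde D$ and $\partial\tilde D$. Let $\gamma\subset\tilde D$ be a compact arc starting on $\partial\tilde D$. As long as $\phi_t$ is defined on $\gamma$, the map $\pi\circ\phi_t$ agrees near $\gamma$ with the extension of a local automorphism of $M'$. By Lemma \ref{aut}, $|V\circ\phi_t|=|d\phi_t(V)|\lesssim|V|$ on $\gamma$. So the orbits have bounded speed, and they exist for all $t$. The same argument for $\phi_{-t}$ and the arc $\phi_t(\gamma)$ gives
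\begin{equation}\label{flow}
|V\circ\phi_t|\asymp|V|\quad\text{on }\gamma,\qquad t\in\mathbb R.
\end{equation}

\emph{Step 4: the imaginary flow.} Changing the sign of $V$ if necessary, we may assume that $iV$ points into $\tilde D$ at every boundary point. Let $y(\tau)$, $0\le\tau<S$, be a maximal trajectory of $iV$ starting on $\partial\tilde D$. It stays in $\tilde D$. Put $\beta(\tau)=|V(y(\tau))|$. By \eqref{grad}, $1/\beta$ is Lipschitz. If $S=\infty$, this gives $\beta\gtrsim1/(1+\tau)$. If $S<\infty$, then $\beta$ is unbounded as $\tau\to S$, and so $\beta\gtrsim1/(S-\tau)$. In both cases
\[
I(S')=\int_0^{S'}\min(\tau,S'-\tau)\,\beta(\tau)^2\,d\tau\to\infty\qquad\text{as }S'\to S .
\]

The map $t+i\tau\mapsto\pi(\phi_t(y(\tau)))$ is holomorphic on the strip $0<\tau<S$ and takes values in $\overline{D'}$. Its squared norm $u$ is bounded. By \eqref{flow}, $\Delta u\asymp\beta(\tau)^2$ and $|u_t|\lesssim\beta(\tau)$. Multiply $\Delta u$ by $\min(\tau,S'-\tau)$, integrate by parts over $[-R,R]\times[0,S']$, divide by $R$, and let $R\to\infty$. The term with $u_{tt}$ disappears, and the term with $u_{\tau\tau}$ is at most a constant times $\sup u$. So $I(S')$ is bounded independently of $S'$. This is a contradiction.
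\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $f$ be a nonconstant germ at a point $p\in M$ near $q$, and write $f^*\alpha'=\mu\alpha$. The Levi form of $M'$ pulls back to $\mu$ times that of $M$. If $\mu\equiv0$, then $df$ vanishes on the complex tangent spaces, and $f$ is constant because $M$ is minimal. So $\mu\not\equiv0$. The Levi nondegenerate points are dense in $M$, since $M$ contains no complex curves. At such a point with $\mu\ne0$, the map $f$ is locally biholomorphic. After moving $p$ slightly, we may thus assume that $f$ is biholomorphic at $p$.

Put $a=f(p)$ and $G=\sigma\circ f^{-1}$. If $p$ lies in a small fixed neighborhood of $q$, then $|G(a)|<\min(\eta_1,\eta_2)$. By Propositions \ref{radius} and \ref{bound}, $G$ extends to $P(a,s_1)$ with $c\ge s_1^2/C$. By Lemma \ref{harnack}(c), $f$ extends to a ball of fixed radius about $p$. If $p$ is close enough to $q$, this ball contains a fixed ball $U_q$ about $q$. Continuation along a path follows by covering the path with finitely many such neighborhoods. By analyticity, the continuation sends $M$ into $M'$.
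\end{proof}

\section{Real-algebraic targets.}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $n=\dim X$, and let $\mathcal M=\{(Z,\bar Z_1):Z_1\in Q_Z\}$ be the complexification of $M$. Let $\Phi$ be a holomorphic lift of $\iota\circ f$ to the vector space $\C^L$ on which the forms in \eqref{herm} are defined. Let $\mathcal K$ be the field of meromorphic germs at $p$. For a subspace $E\subset\mathcal K^L$, let $E^\perp$ consist of those $u\in\mathcal K^L$ for which $H_j(u(Z),e(Z_1))=0$ on $\mathcal M$, for all $j$ and all $e\in E$. This orthogonality relation is symmetric, and $\Phi$ is orthogonal to itself. Put $E_1=(\mathcal K\Phi)^\perp$ and $E_2=E_1^\perp$. Then
\begin{equation}\label{dual}
E_1=E_2^\perp,\qquad E_2=E_1^\perp,\qquad\Phi\in E_1\cap E_2 .
\end{equation}
We show that a pair with $E_1=E_2^\perp$ and $E_2=E_1^\perp$, given at a point $p$ near $q\in M$, extends meromorphically to a neighborhood $U_q$ that depends only on $M$ and $q$.

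Take coordinates $Z=(z,w)$ at $q$ in which the Segre varieties are graphs over the $z$-space. Let $\mathcal L_i$ be the vector fields on $\mathcal M$ that differentiate in $\bar z_1$ with $Z$ fixed. For a subspace $E$, differentiate the equations defining $E^\perp$ by all the $\mathcal L^\alpha$, treating $u$ as constant. This gives a linear system for $u$ over the field of meromorphic germs on $\mathcal M$, and its solution space is stable under the $\mathcal L_i$. Applying $\mathcal L_i$ to a vector of the reduced echelon basis gives a solution with zero pivot entries, that is, zero. So this basis depends only on $Z$, and it is a basis of $E^\perp$. It is given by Cramer's rule.

Let $u$ be the list of all entries of the echelon bases of $E_1$ and $E_2$. We conclude that $u(Z)$ is a rational function of finitely many derivatives of $\bar u$ at $\bar Z_1$, with coefficients holomorphic on a fixed neighborhood of $(q,\bar q)$ in $\mathcal M$, and with denominator not identically zero. By differentiation, the same is true of every derivative of $u$.

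Consider the Segre chains $Z_0,\dots,Z_{2k}$, where $Z_{j+1}\in Q_{Z_j}$. After conjugating every other point, they are parametrized holomorphically by $Z_0$ and by the $z$-coordinates $t$ of the remaining points, with $t$ in a fixed polydisc. Put $v(Z_0,t)=Z_{2k}$. The projection to each consecutive pair is a submersion onto $\mathcal M$, so no denominator vanishes identically when we iterate the above formulas. Hence $u\circ v$ extends from a neighborhood of the constant chain at $p$ to a meromorphic map $\Psi(Z_0,t)$, defined for $Z_0$ near $p$ and for all $t$.

Call a chain symmetric if $Z_j=Z_{2k-j}$. The symmetric chains starting at $p$ form a connected set on which $v=p$. Therefore $\Psi=u\circ v$ near each of them. By the minimality criterion of \cite{ber} (see \cite[\S2]{mz}), for some $k$ the map $v(q,\cdot)$ has rank $n$ at a symmetric chain. The implicit function theorem then gives a ball $U_q$ and a holomorphic map $t(Z_0,Z)$ on $U_q\times U_q$ such that $v(Z_0,t(Z_0,Z))=Z$ and the chain $t(Z_0,Z_0)$ is symmetric. For $p\in M\cap U_q$, the map $\Psi(p,t(p,Z))$ equals $u(Z)$ near $p$. It is the required meromorphic extension to $U_q$.

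The relations $E_1=E_2^\perp$ and $E_2=E_1^\perp$ persist under continuation along $M$, because the generic ranks of the linear systems do not change. So the pair continues along all paths in $M$. By the monodromy theorem, $E=E_1\cap E_2$ becomes a meromorphic map into a Grassmannian, on a neighborhood $U$ of $M$ that depends only on $M$.

Take the set $\{(Z,z'):\iota(z')\in\PP E(Z)\}$ over the points where $E$ is holomorphic. Let $A$ be an irreducible component of its closure in $U\times\PP^N$ that contains the graph of $f$. Let $Z\in M$ be a point where $E$ is holomorphic. Since $E\subset E^\perp$ and $Z\in Q_Z$, the fiber $A_Z$ lies in $M'$. If $Z$ is near $p$, then also $f(Q_Z)\subset Q'_{w'}$ for all $w'\in A_Z$, by \eqref{dual}. If $\dim A>n$, then $A_Z$ contains a curve through $f(Z)$, contrary to $(*)$. So $\dim A=n$, and the fibers are finite outside a proper analytic subset of $U$. As $M$ is generic, this subset meets $M$ in a nowhere dense set.
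\end{proof}

\section{Counterexamples.}

We use the following fact from \cite{cm}. Suppose that $n\ge3$ and that a hypersurface is given by $\re w=|z|^2+p_4(z,\bar z)$ up to terms of weight at least $5$, where $p_4$ is homogeneous of degree $4$. If the part of $p_4$ of bidegree $(2,2)$ is not divisible by $|z|^2$, then the curvature at the origin is nonzero.

\begin{proof}[Proof of Theorem \ref{t2}]
Use coordinates $(z,t,w)\in\C^{n-2}\times\C\times\C$. For small $\epsilon>0$, let $M$ be a small neighborhood of $0$ in the hypersurface
\begin{equation}\label{M}
\re w=|z|^2+|tw|^2+\epsilon\re(\bar t\,z_1^3)+\epsilon|t|^4|w|^2\im w .
\end{equation}
On $M$ we have $\re w\ge\frac12(|z|^2+|tw|^2)$. So $M\cap\{w=0\}$ is the disc $\Delta=M\cap\{z=w=0\}$. With the principal branch of $\log w$, the map
\[
f(z,t,w)=(z',t',w')=\big(z/\sqrt w,\ t\sqrt w,\ w^{i}\big)
\]
is locally biholomorphic near $M\setminus\Delta$. Put $\vartheta=-\log|w'|=\arg w$. Dividing \eqref{M} by $|w|$ gives
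\begin{equation}\label{M'}
\cos\vartheta=|z'|^2+|t'|^2+\epsilon\re\big(\bar t'z_1'^3e^{2i\vartheta}\big)+\epsilon|t'|^4\sin\vartheta .
\end{equation}
Let $M'$ be the set defined by \eqref{M'} in the region $|z'|^2+|t'|^2<4$, $|\vartheta|<2$. Then $f(M\setminus\Delta)\subset M'$.

For $\epsilon=0$, the set $M'$ is the hypersurface of Burns and Shnider \cite{bs}. It is smooth, compact and connected, and it is locally equivalent to the sphere. Hence for small $\epsilon$ it is still compact, connected and strictly pseudoconvex. It follows that $M$ is strictly pseudoconvex off $\Delta$. So $M$ is pseudoconvex and contains no complex hypersurface, that is, $M$ is minimal.

The Segre variety of $(z,t,w)$, intersected with $\{\tilde t=0\}$, is given in the variables $(\tilde z,\tilde w)$ by
\[
\overline{\tilde w}=-w+2\,z\cdot\overline{\tilde z}+\epsilon\,t\,\overline{\tilde z}_1^{\,3}.
\]
It determines $(z,t,w)$. So the Segre map is injective, and $M$ is essentially finite.

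At a point $(0,0,iu)$ with $u>0$, use the coordinates $z$, $t_1=tw$ and $w-iu$. Then \eqref{M} has the form described at the beginning of this section, and the part of bidegree $(2,2)$ is $\epsilon|t_1|^4/u$. It is not divisible by $|z|^2+|t_1|^2$. So $M'$ is nonspherical.

Finally, suppose that a correspondence on a ball $U$ about $0$ contains the graph of a germ of $f$. Then it contains the graphs of all continuations of that germ in $U\setminus\{w=0\}$. Since $w^i$ has infinitely many branches, the generic fiber is infinite. This is impossible for an analytic set of dimension $n$ in $U\times\PP^n$.
\end{proof}

We conclude by checking that the remaining hypotheses of Theorem \ref{t1} cannot be dropped.

\emph{Larger dimension, and spherical targets.} The restriction of $f$ to $\{t=0\}$ sends the Heisenberg hypersurface $\{\re w=|z|^2\}\subset\C^{n-1}$, minus the origin, into the nonspherical hypersurface $M'\subset\C^n$. It does not extend to the origin. Regarded as a map into the slice $M'\cap\{t'=0\}$, it is the example of \cite{bs} with a spherical target.

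\emph{Targets in manifolds that are not Stein.} Let $C$ be a compact Riemann surface of genus $3$. Let $\mathcal E\to C$ be a line bundle of degree $-1$, with a Hermitian metric whose curvature is a constant multiple of the hyperbolic area form. Its pull-back to the upper half-plane is the trivial bundle with metric $|z|^2(\im w)^{-1/2}$. So the unit sphere bundle $M'$ of $\mathcal E\oplus\mathcal E$ is covered by the part $z\ne0$ of the finite type hypersurface
\[
M=\{(z,w)\in\C^2\times\C:\im w=|z|^4\}.
\]
Thus $M'$ is compact and strictly pseudoconvex. In suitable local coordinates it is given by $\re\zeta=\log(1+|\xi_1|^2)-\frac12\log(1-2|\xi_2|^2)$. The quartic term $-\frac12|\xi_1|^4+|\xi_2|^4$ is not divisible by $|\xi|^2$, so $M'$ is nonspherical. The covering map has no limit at $0\in M$, since its projection to $C$ is the universal covering of $C$, applied to $w$.

\emph{Weakly pseudoconvex targets.} The map $(z,w)\mapsto(z/w^{1/4},w^i)$ sends $\{\re w=|z|^4\}\subset\C^3$, minus the origin, into the hypersurface $\{|z'|^4=\cos\log|w'|,\ |\log|w'||\le\pi/2\}$. This target is compact, pseudoconvex and of finite type. By the previous computation it is nowhere spherical. The map does not extend to the origin, even as a correspondence.

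\end{document}
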